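\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dem}{\noindent\textbf{Proof: }}
\newcommand{\rem}{\noindent\textbf{Remark: }}
\newcommand{\carre}{\hfill$\Box$\medskip}

\newtheorem{RecThm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{VOLUME FORM AND INTERSECTION NUMBERS ON MODULI SPACES OF FLAT SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

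\begin{abstract}
Geodesic triangulations define a volume form on the moduli spaces of flat surfaces with prescribed cone angles and linear holonomy. In genus zero, with angles less than $2\pi$, Nguyen showed that it is proportional to the complex hyperbolic volume form, that is, to the top power of the curvature of the area metric. This power vanishes as soon as one angle is a multiple of $2\pi$. We find what replaces it, in every genus and with the exact constant. For non-trivial holonomy of finite order, we prove that the total volume is an explicit multiple of an intersection number, in which each angle in $2\pi\Z$ contributes one $\psi$-class. This applies to every component of every stratum of primitive $k$-differentials of finite area, $k\geq2$. For $k=2$ it proves the conjecture of Chen, M\"oller and Sauvaget on the Masur--Veech volumes of strata of quadratic differentials.
\end{abstract}

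\tableofcontents

\section{Introduction}

In \cite{Ng1}, Nguyen used the linear equations satisfied by the edges of a geodesic triangulation to define a volume form $\mu_\Tr$ on moduli spaces of flat surfaces with erasing forest. His main theorem identifies this form, up to unspecified constants, in two cases. For translation surfaces it is the Masur--Veech form, and for convex polyhedra it induces Thurston's complex hyperbolic volume form \cite{Thu}. The second identification makes the volume a characteristic number. In this paper we extend that conclusion to all flat surfaces whose linear holonomy is finite and non-trivial. These are the surfaces defined by primitive $k$-differentials, $k\geq2$.

Much is known when no cone angle is a multiple of $2\pi$. The volume form is then proportional to the top power of the curvature of the area metric \cite{Vee,Sau}, and its integral is an intersection number by the work of Costantini--M\"oller--Zachhuber \cite{CMZ} (see also \cite{KN2}). Volumes were computed by McMullen \cite{McM} and Koziarz--Nguyen \cite{KN} for convex polyhedra, by Chen--M\"oller--Sauvaget \cite{CMS} for quadratic differentials with odd zeros, and by Sauvaget \cite{Sau} for all $k$. For trivial holonomy, an intersection formula for all strata is due to Chen--M\"oller--Sauvaget--Zagier \cite{CMSZ}, whose proof relies on counting torus covers.

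A cone point whose angle is a multiple of $2\pi$ can be moved without changing the area, so the curvature form is degenerate when such points are present. The volume is still finite \cite{Ng2}. For $k=2$, Chen--M\"oller--Sauvaget conjectured an intersection formula for it \cite[Conjecture 1.1]{CMS}, and Sauvaget \cite{Sau} proposed an extension to all $k$. The question is listed as open in \cite[Problem 3.10]{CM} and in \cite{MP}. Exact volumes of strata with even zeros have been obtained by other methods in genus zero \cite{AEZ}, in low dimension \cite{Gou}, and for two series in genus one \cite{RZ}. Our results can be summarized as follows.

\begin{RecThm}
For any genus, any cone angles, and any non-trivial linear holonomy, the volume form induced by $\mu_\Tr$ is an explicit constant times the product of a power of the curvature form and of the area forms of the relative periods.

If the holonomy is finite, the total volume of each connected component of the moduli space is an explicit constant times
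$$\int\xi^{2g-3+n-r}\,\psi_1\cdots\psi_r ,$$
where $\xi$ is the tautological class, and $p_1,\dots,p_r$ are those among the $n$ cone points whose angles are multiples of $2\pi$. In particular, the volume conjecture of Chen--M\"oller--Sauvaget holds.
\end{RecThm}

The proof uses neither counting nor recursion. An integration by parts replaces the area forms of the relative periods by the determinant of a matrix of closed $(1,1)$-forms, whose potentials are Green functions. In cohomology this matrix is $\mathrm{diag}(\psi_1,\dots,\psi_r)$ plus boundary terms, and we show that the boundary terms do not contribute to the volume.

\section{Background and statement of main results}

\subsection{Flat surfaces and their volume form}

Let $X$ be a closed connected oriented flat surface of genus $g$, with cone angles $2\pi a_1,\dots,2\pi a_n$ at the points of $\Sigma=\{p_1,\dots,p_n\}$. Thus $a_j>0$ and $\sum a_j=2g-2+n$. We number the points so that $a_j\in\Z$ exactly when $j\leq r$, and we call $p_1,\dots,p_r$ the \emph{integral points}. Set
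$$s=n-r,\qquad N=2g-2+s,\qquad d=N+r-1,\qquad \nu=g-1+\sum_j\{a_j\},$$
where $\{a\}$ is the fractional part of $a$. \emph{We always assume that the linear holonomy of $X$ is non-trivial.}

The differential $\omega$ of the developing map is a $1$-form with values in a unitary local system $L$ of rank one on $X\setminus\Sigma$. Take a geodesic triangulation with vertex set $\Sigma$. Let $C^1$ and $C^2$ be the spaces of $L$-valued cochains on its open edges and triangles. They have bases which are canonical up to factors of modulus one. The coboundary $\delta:C^1\to C^2$ is onto, because $L$ is non-trivial, and its kernel is $V=H^1_c(X\setminus\Sigma;L)$, of dimension $N+r$. We denote by $\mu_\Tr$ the volume form on $V$ induced by the Lebesgue measures through the exact sequence
$$0\longrightarrow V\longrightarrow C^1\overset{\delta}{\longrightarrow}C^2\longrightarrow0 .$$
For a surface with erasing forest this is the form of \cite{Ng1}. There each edge of the forest is doubled, but the extra coordinate is eliminated by an equation in which its coefficient has modulus one.

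The area is given by the Hermitian form $h(\alpha,\alpha')=\frac{\imath}{2}\int_X\alpha\wedge\bar\alpha'$ on $V$. Its kernel is $R=\bigoplus_{i\leq r}L_{p_i}\simeq\C^r$, and the induced form on $H=V/R$ has signature $(N-\nu,\nu)$, see \cite[\S14]{Vee}. (The positive part $H^{1,0}$ consists of the forms $f\omega$ with $\mathrm{div}(f)\geq\sum(1-\lceil a_j\rceil)p_j$, and Riemann--Roch gives its dimension.) After choosing a complement of $R$, we write the elements of $V$ as $(v,z_1,\dots,z_r)$ with $v\in H$. The $z_i$ are the \emph{relative periods}.

Let $V^+$ and $H^+$ be the cones of positive vectors. By \cite{Vee}, the surfaces near $X$ with the same angles and linear holonomy are parametrized, up to homothety, by an open subset of $\PP V^+$. For a Borel subset $\mathcal{U}$ of $\PP V^+$ put
$$\mu^1_\Tr(\mathcal{U})=\mu_\Tr\{x\in V^+:\ [x]\in\mathcal{U},\ h(x,x)\leq1\}.$$
We write $dd^c=\frac{\imath}{2\pi}\partial\bar\partial$, and we set
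$$\Omega=dd^c\log h(v,v),\qquad \eta_i=\frac{\imath}{2}\,\frac{dz_i\wedge d\bar z_i}{h(v,v)} .$$
Here and below, points of $\PP V^+$ are represented locally by vectors on which a fixed linear function of $v$ equals $1$. The form $\Omega$ is the \emph{curvature form}. It is pulled back from $\PP H^+$, so $\Omega^N=0$.

\subsection{Finite holonomy}

Suppose that the holonomy has order $k\geq2$. Then $q=\omega^k$ is a primitive $k$-differential, of order $k(a_j-1)$ at $p_j$. Let $B\subset\mathcal{M}_{g,n}$ be a connected component of the space of such differentials up to scale. It is a smooth algebraic orbifold of dimension $d$, on which the charts above are holomorphic \cite{BCGGM,Ng2}. We put $\Vol(B)=\mu^1_\Tr(B)$. All integrals are taken in the orbifold sense.

Let $\bar B$ be the closure of $B$ in the projectivization of the vector bundle over $\overline{\mathcal{M}}_{g,n}$ with fibres $H^0(X,K_X(\Sigma)^{\otimes k})$. This is the incidence variety compactification of \cite{BCGGM}. On $\bar B$ we have the class $\xi=\frac1k c_1(\mathcal{O}(1))$, and the classes $\psi_j$ of the cotangent lines at the points $p_j$.

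\subsection{Main results}

Put $(N)_r=N(N+1)\cdots(N+r-1)$ and
$$C_a=\frac{(-1)^\nu\,(2\pi)^N}{(2g-2+n)!\,\prod_{j>r}|2\sin\pi a_j|}.$$
Our first statement is local, and holds for arbitrary real angles.

\begin{proposition}\label{prA}
For any non-trivial linear holonomy,
$$\mu^1_\Tr=C_a\,(N)_r\ \Omega^{N-1}\wedge\eta_1\wedge\dots\wedge\eta_r .$$
\end{proposition}

For instance, if $g=0$ and all $a_j<1$, the complex hyperbolic volume form in \cite{Ng1} is $\mu_{\mathrm{Hyp}}=(-\pi\Omega)^{n-3}/(n-3)!$, and we get $\mu^1_\Tr/\mu_{\mathrm{Hyp}}=\pi/\big(4(n-2)\prod\sin\pi a_j\big)$. When $r=0$, the proposition is contained, up to normalization, in \cite{Vee,Sau}. The main result of this paper is global.

\begin{theorem}\label{thB}
Let $k\geq2$, and let $B$ be a connected component of a projectivized stratum of primitive $k$-differentials of finite area. Then
$$\Vol(B)=C_a\int_{\bar B}\xi^{N-1}\,\psi_1\cdots\psi_r .$$
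\end{theorem}

The case $r=0$ is the known one \cite{CMZ,CMS,Sau}. For $k=2$, we use the usual normalization of the Masur--Veech volume \cite{AEZ,CMS}, recalled in Section \ref{secCor}.

\begin{corollary}[Conjecture 1.1 of \cite{CMS}]\label{corC}
Let $\mathcal{Q}$ be a stratum, or a connected component of a stratum, of primitive quadratic differentials with at most simple poles in genus $g$. Assume that the singularities are labeled, that the first $r$ have even order, and that the other $s$ have odd order. Then
$$\vol(\mathcal{Q})=\frac{2^{r-s+3}(2\pi\imath)^{2g-2+s}}{(2g-3+r+s)!}\int_{\PP\overline{\mathcal{Q}}}c_1(\mathcal{O}(1))^{2g-3+s}\,\psi_1\cdots\psi_r .$$
\end{corollary}

Proposition \ref{prA} is proved in Section \ref{secLoc}. Sections \ref{secGreen} to \ref{secPf} contain the proof of Theorem \ref{thB}, and Section \ref{secCor} that of Corollary \ref{corC}. An estimate for Green functions is postponed to the Appendix.

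\section{Comparison with the curvature form}\label{secLoc}

Let $\vol_h$ be the Lebesgue measure of $H$ in an $h$-orthonormal basis, and let $\vol_R$ be that of $R$. For $k$-differentials, their product is, up to a constant, the volume form introduced in \cite{Ng2}.

\begin{lemma}\label{lmTors}
We have $\mu_\Tr=2^N\prod_{j>r}|2\sin\pi a_j|^{-1}\ \vol_h\otimes\vol_R$. In particular, $\mu_\Tr$ does not depend on the triangulation.
\end{lemma}

\dem We use two properties of the absolute value of Reidemeister torsion with unitary coefficients \cite{Mil}. It is invariant under subdivisions and collapses. For a pair of complexes, the torsion of the larger one is the product of the torsions of the subcomplex, of the pair, and of the long exact sequence.

Let $X_0$ be the surface obtained by removing small discs around the $p_j$, decomposed into truncated triangles. The cochain complex of $(X_0,\partial X_0)$ is $\delta:C^1\to C^2$. Its torsion is $1$ when $V$ is given the volume form $\mu_\Tr$. The surface $X_0$ collapses onto the dual graph, whose cochain complex is the adjoint of $\delta$. So $H^1(X_0;L)=\bar V^*$, and $X_0$ has torsion $1$ for the volume form dual to $\mu_\Tr$.

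The complex of the $j$-th boundary circle is the multiplication by $1-e^{\pm2\pi\imath a_j}$ on $\C$. If $j>r$, it is acyclic, and this number has modulus $|2\sin\pi a_j|$. If $j\leq r$, its torsion is $1$ for the unit bases. The long exact sequence reads
$$0\longrightarrow R\longrightarrow V\longrightarrow\bar V^*\longrightarrow\bar R^*\longrightarrow0 .$$
The middle map is given by the pairing $\int\alpha\wedge\bar\alpha'=-2\imath h(\alpha,\alpha')$, and the next one is, up to sign, the transpose of the inclusion of $R$. Multiplicativity therefore gives
$$|\det(2h)|=\prod_{j>r}|2\sin\pi a_j|$$
in a basis of $H$ which has volume $1$ for $\mu_\Tr/\vol_R$. Such a basis has volume $|\det h|$ for $\vol_h$. \carre

\noindent\textbf{Proof of Proposition \ref{prA}: } Take orthonormal coordinates on $H$, and write a vector of $V$ as $t\cdot(1,w,z)$ with $w\in\C^{N-1}$. Let $h$ also denote the area of $(1,w,z)$, and let $\mathrm{Leb}$ denote Lebesgue measure. Then $\vol_h\otimes\vol_R=|t|^{2d}\,\mathrm{Leb}(t,w,z)$. Integration over $|t|^2\leq1/h$ gives
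$$\frac{\pi}{(N+r)\,h^{N+r}}\,\mathrm{Leb}(w,z).$$
The complex Hessian of $\log h$ in the variables $w$ has determinant $(-1)^\nu h^{-N}$, so
\begin{equation}\label{eqOm}
\Omega^{N-1}=\frac{(-1)^\nu(N-1)!}{\pi^{N-1}h^N}\,\mathrm{Leb}(w).
\end{equation}
Since $(N+r)(N-1)!\,(N)_r=(2g-2+n)!$, Lemma \ref{lmTors} gives the result. \carre

\section{Green functions}\label{secGreen}

From now on, $B$ is as in Theorem \ref{thB}.

\subsection{A compact base}

A point of $B$ has a canonical connected cyclic cover $\hat X\to X$ of degree $k$, on which $\omega$ is a holomorphic $1$-form. Let $\zeta=e^{2\pi\imath/k}$, and let $\tau$ be the deck transformation with $\tau^*\omega=\zeta\omega$. A subscript $\zeta$ will denote the $\zeta$-eigenspace of $\tau$. We have
$$H=H^1(\hat X,\C)_\zeta=H^{1,0}\oplus H^{0,1},\qquad h(\alpha,\alpha')=\frac{\imath}{2k}\int_{\hat X}\alpha\wedge\bar\alpha',\qquad v=[\omega].$$
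The decomposition is $h$-orthogonal, and $h$ is positive on $H^{1,0}$ and negative on $H^{0,1}$. Changing the sign on $H^{0,1}$ gives the Hodge norm $\|\cdot\|$. The cover is ramified exactly over $p_{r+1},\dots,p_n$. For $i\leq r$, choose $\hat p_i$ above $p_i$. As relative periods we may take
\begin{equation}\label{eqz}
z_i=(1-\zeta)^{-1}\int_{\tau\hat p_i}^{\hat p_i}\omega ,
\end{equation}
along paths which vary continuously with the surface.

The stack of pointed admissible $\Z/k\Z$-covers is proper \cite{ACV}. Consider the closure of the locus of the triples $(\hat X,(\hat p_i),[\omega])$ in the projectivized Hodge bundle over this stack. By Chow's lemma and resolution of singularities, it is dominated by a smooth projective variety $M$ of dimension $d$ with the following data.
\begin{itemize}
\item A divisor $D=\sum D_l$ with simple normal crossings, whose complement $U$ is \'etale over $B$.
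\item A family of admissible covers $\hat\X\to\X$ of stable $n$-pointed curves over $M$, with the action of $\tau$ and the sections $\hat p_i$. We write $\pi:\hat\X\to M$ for the projection.
\item A line subbundle $\LL$ of $E=(\pi_*K_{\hat\X/M})_\zeta$, spanned by $\omega$ over $U$. Here $K$ denotes the dualizing sheaf.
\end{itemize}
The $k$-th power of a local generator of $\LL$ descends to a section of $K_{\X/M}(\Sigma)^{\otimes k}$ which vanishes identically on no fibre. Hence there is a generically finite map $M\to\bar B$ under which $\xi$ pulls back to $-c_1(\LL)$. The class $\psi_i$ pulls back to that of the cotangent line at $\hat p_i$. Passing to $M$ multiplies both sides of Theorem \ref{thB} by the same degree. By Proposition \ref{prA}, we therefore have to prove
\begin{equation}\label{eqGoal}
(N)_r\int_U\Omega^{N-1}\wedge\eta_1\wedge\dots\wedge\eta_r=\int_M\xi^{N-1}\psi_1\cdots\psi_r .
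\end{equation}

\subsection{Definitions}

For $i\leq r$, let $P_i=\sum_{b=0}^{k-1}\zeta^b[\tau^b\hat p_i]$. This is a divisor with complex coefficients, of degree zero on the fibres. As $\zeta\neq1$, each smooth fibre carries a unique function $G_i$ such that
$$dd^cG_i=-\delta_{P_i},\qquad G_i\circ\tau=\zeta G_i .$$
By elliptic regularity, $G_i$ is smooth on $\pi^{-1}(U)$ away from $P_i$, and $G_i+\log|x|^2$ is smooth near the section $\hat p_i$, where $x$ is a local equation of this section. On $\pi^{-1}(U)$, the current
$$F_i=dd^cG_i+\delta_{P_i}$$
is thus a smooth closed $(1,1)$-form. It vanishes on the fibres, and $\tau^*F_i=\zeta F_i$.

Fix a smooth metric over $M$ on the cotangent line at $\hat p_i$, and let $\Psi_i$ be its Chern form. Define functions on $U$ by
$$G_{ij}=G_i(\hat p_j)\quad(i\neq j),\qquad G_{ii}=(G_i+\log|x|^2)(\hat p_i)-\log\|dx\|^2 .$$
The latter does not depend on $x$. Set
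\begin{equation}\label{eqbeta}
\beta_{ij}=-\hat p_j^*F_i=\delta_{ij}\Psi_i-dd^cG_{ij}.
\end{equation}
For $c\in\C^r$ we write $\beta(c)=\sum c_i\bar c_j\beta_{ij}$, and similarly for other matrices.

In a smooth local trivialization of the family, with real coordinates $u_b$ on the base, we have
\begin{equation}\label{eqF}
F_i=\sum du_b\wedge e_b+\sum f_{bb'}\,du_b\wedge du_{b'},
\end{equation}
where the $e_b$ are $1$-forms on the fibre. Since $dF_i=0$, each $e_b$ is closed and $\partial_be_{b'}-\partial_{b'}e_b$ is exact. So $\theta_i=\sum du_b\otimes[e_b]$ is a \emph{closed} $1$-form with values in the flat bundle $H$. It is defined on all of $U$, because $\theta_i(t)$ is the class on the fibre of the contraction of $F_i$ with any lift of the tangent vector $t$. We extend $h$ to $H$-valued forms by $h(\alpha\otimes e,\alpha'\otimes e')=h(e,e')\,\alpha\wedge\bar\alpha'$.

\subsection{Local formulae}

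Parts (i) and (ii) of the next lemma are twisted versions of classical facts on the curvature of the height pairing \cite{Del,Hain}; compare also \cite{KM}.

\begin{lemma}\label{lmForms}
\begin{itemize}
\item[(i)] $\beta_{ij}=-2\imath\,h(\theta_i,\theta_j)$.
\item[(ii)] The forms $\beta(c)$ are semi-positive. The quadratic form associated with $\beta_{ii}$ is a fixed positive multiple of $t\mapsto\|\theta_i(t)\|^2$.
\item[(iii)] On the level sets of $v$, we have $\eta_i=-2\imath\,h(\theta_i,v)\wedge h(v,\theta_i)/h(v,v)$.
\end{itemize}
\end{lemma}

\dem For a smooth form $\alpha$ on the total space with $\tau^*\alpha=\zeta\alpha$, we have
\begin{equation}\label{eqpush}
\tfrac1k\pi_*(\alpha\wedge\bar F_j)=\hat p_j^*\alpha+\tfrac1k\pi_*(\alpha\wedge dd^c\bar G_j).
\end{equation}
Take $\alpha=F_i$. The last term is $\frac1kdd^c\pi_*(\bar G_jF_i)$, which is zero since $F_i$ vanishes on the fibres. By (\ref{eqF}), the left side is $2\imath h(\theta_i,\theta_j)$. This proves (i).

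Since $F_i$ has type $(1,1)$, the $(1,0)$-part of $\theta_i$ takes values in $H^{0,1}$, and its $(0,1)$-part takes values in $H^{1,0}$. Write $\sum c_i\theta_i=\sum\alpha_b\otimes e^-_b+\sum\bar\alpha'_b\otimes e^+_b$ in orthonormal bases of these two spaces, with $\alpha_b,\alpha_b'$ of type $(1,0)$. Then $\beta(c)=2\imath\sum\alpha_b\wedge\bar\alpha_b+2\imath\sum\alpha'_b\wedge\bar\alpha'_b$, which gives (ii).

Over a small piece of a level set of $v$, the fibrewise primitive $\int_{\hat p_i}\omega$ is a multivalued function on the total space with constant periods. Project its differential to the $\zeta$-eigenspace. We get a closed $1$-form $\tilde\omega$ which restricts to $\omega$ on the fibres, and (\ref{eqz}) gives $dz_i=\hat p_i^*\tilde\omega$. Apply (\ref{eqpush}) to $\tilde\omega$, with $j=i$. The last term is a multiple of the differential of the function $\int_{\hat X}\omega\wedge d^c\bar G_i$. This function is a multiple of $\int_{\hat X}\omega\wedge d\bar G_i=0$. By (\ref{eqF}), the left side is $2\imath h(v,\theta_i)$. Hence $dz_i=2\imath h(v,\theta_i)$ on the level set, and (iii) follows. \carre

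\subsection{Behaviour near the boundary}

For $m\in M$, let $\Gamma_m$ be the dual graph of the fibre $\hat X_m$, and put
$$\gamma(m)=\dim H_1(\Gamma_m,\C)_\zeta=\dim H_1(\Gamma_m,\C)_{\bar\zeta}.$$

\begin{definition}
A component $D_l$ of $D$ is \emph{good} if $\gamma=0$ at its general point, and \emph{bad} otherwise.
\end{definition}

Choose a smooth metric on each $\mathcal{O}(D_l)$ for which the canonical section $\sigma_l$ has norm at most $1$. Put
$$Y_l=-\log\|\sigma_l\|^2,\qquad Y=2+\sum_lY_l,\qquad Y_{\rm bad}=1+\sum_{l\ \rm bad}Y_l .$$
The form $dd^cY_l$ on $U$ extends smoothly to $M$, where it represents $[D_l]$. We say that $c\in\C^r$ is \emph{neutral at $m$} if $P_c=\sum c_iP_i$ has degree zero on every irreducible component of $\hat X_m$.

\begin{proposition}\label{prGreen}
For each good $D_l$ there is a positive semi-definite Hermitian $r\times r$ matrix $Q_l$, such that for every $c\in\C^r$:
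\begin{itemize}
\item[(i)] $G(c)=\sum_{l\ \rm good}Q_l(c)\,Y_l+O(Y_{\rm bad})$ on $U$;
\item[(ii)] $Q_l(c)=0$ if $c$ is neutral at some point of $D_l$.
\end{itemize}
\end{proposition}

The proof is given in the Appendix. In view of (\ref{eqbeta}), we define classes in $H^2(M,\C)$ by
$$\mathbf{b}_{ij}=\delta_{ij}\psi_i-\sum_{l\ \rm good}(Q_l)_{ij}[D_l].$$
We will prove (\ref{eqGoal}) by showing that its left side equals, successively,
$$\int_U\Omega^{N-1}\wedge\det(\beta_{ij}),\qquad\int_M\xi^{N-1}\det(\mathbf{b}_{ij}),\qquad\int_M\xi^{N-1}\psi_1\cdots\psi_r .$$

\section{Forms with logarithmic potentials}\label{secTame}

Fix a K\"ahler form $A$ on $M$ with $A\pm dd^cY\geq0$. All forms and functions in this section are smooth on $U$. The following lemma is an elementary case of the monotonicity of Monge--Amp\`ere masses, see \cite{BEGZ}.

\begin{lemma}\label{lmComp}
Let $S$ be a closed positive $(d-1,d-1)$-form with $\int_UA\wedge S<\infty$. Let $\alpha$ and $\alpha'=\alpha+dd^cf$ be semi-positive $(1,1)$-forms, where $f\geq-C\log Y$ for some constant $C$. Then $\int_U\alpha\wedge S\leq\int_U\alpha'\wedge S$.
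\end{lemma}

\dem Assume first that $f$ tends to $+\infty$ along $D$. Let $\chi$ be a smooth convex function which is constant on $(-\infty,t]$ and is the identity on $[t+2,\infty)$. Then
$$\alpha+dd^c\chi(f)=(1-\chi'(f))\,\alpha+\chi'(f)\,\alpha'+\chi''(f)\,df\wedge d^cf\geq0 .$$
This form equals $\alpha$ on $\{f<t\}$, and it differs from $\alpha'$ by $dd^c$ of a function with compact support. Stokes' theorem gives $\int_{f<t}\alpha\wedge S\leq\int_U\alpha'\wedge S$, and we let $t\to\infty$. In general, apply this case to $\alpha+\varepsilon A$ and $f+\varepsilon Y$, and let $\varepsilon\to0$. \carre

\begin{definition}
A $(1,1)$-form on $U$ is \emph{tame} if it is semi-positive and equal to $\alpha_0+dd^cu$, where $\alpha_0$ is a smooth closed real $(1,1)$-form on $M$ and $u=O(Y)$.
\end{definition}

The forms $\beta(c)$ are tame, by Lemma \ref{lmForms} and Proposition \ref{prGreen}. Let us examine $\Omega$, and the first Chern form $\lambda$ of $(E,h)$. Near a node $xx'=f$, a local section of $E$ is a bounded multiple of $dx/x$, and $-\log|f|=O(Y)$. So $h$ lies between $C^{-1}$ and $CY$ times a smooth metric on $E$. It follows that $\Omega$ and $\lambda$ are of the form $\alpha_0+dd^cu$ with $u=O(\log Y)$. For $\Omega$, the class of $\alpha_0$ is $\xi$.

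Let $\nabla v$ be the $h$-orthogonal projection of $dv$ to $v^\perp$. It is a $(1,0)$-form, and
$$\Omega=\frac{\imath}{2\pi}\,\frac{h(\nabla v,\nabla v)}{h(v,v)}=\Omega'-\Omega'',$$
where the semi-positive forms $\Omega'$ and $\Omega''$ come from the components of $\nabla v$ in $H^{1,0}$ and $H^{0,1}$. At a given point, take a holomorphic frame $(e_b)$ of $E$ which is orthonormal there, with $e_1$ proportional to $v$ and all $de_b$ taking values in $H^{0,1}$ at that point. Then $\lambda=-\frac{\imath}{2\pi}\sum h(de_b,de_b)$. All the terms of this sum are semi-positive, and the first one is $\Omega''$. Hence $\lambda\geq\Omega''$. We conclude that $\lambda$ and $\Omega+2\lambda$ are tame, and that
\begin{equation}\label{eqdom}
\Omega+2\lambda\geq\Omega'+\Omega''.
\end{equation}

\begin{lemma}\label{lmTame}
\begin{itemize}
\item[(i)] A product of $d$ tame forms has finite integral over $U$.
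\item[(ii)] If $\alpha_1,\dots,\alpha_r$ are smooth closed real $(1,1)$-forms on $M$, then
$$\int_U\Omega^{N-1}\wedge\alpha_1\wedge\dots\wedge\alpha_r=\int_M\xi^{N-1}[\alpha_1]\cdots[\alpha_r].$$
\end{itemize}
\end{lemma}

\dem We prove (i) by induction on the number of factors different from $A$. Let $\alpha=\alpha_0+dd^cu$ be such a factor, with $u\leq CY$, and let $S$ be the product of the others. For $t$ large, $\alpha'=\alpha_0+C\,dd^cY+tA$ is a smooth positive form on $M$. Lemma \ref{lmComp}, with $f=CY-u$, gives $\int(\alpha+tA)\wedge S\leq\int\alpha'\wedge S\leq C'\int A\wedge S<\infty$.

In (ii), each factor is a difference of two tame forms $\alpha_0+dd^cu$ with $u=O(\log Y)$. Adding a multiple of $A$ to both, we may assume $\alpha_0\geq0$. In a product of such forms, Lemma \ref{lmComp} applies in both directions. So we can replace the factors by their smooth parts $\alpha_0$, one at a time, without changing the integral. \carre

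\section{Elimination of the relative periods}\label{secElim}

If $h$ were definite, the next lemma would compute the mean value of a polynomial on a projective space. Replacing an invariant form by a cohomologous characteristic form is a familiar idea for volumes of locally homogeneous spaces, see for instance \cite{Tho}. We need an explicit primitive.

Let $\square=\sum\epsilon_b\,\partial^2/\partial v_b\partial\bar v_b$, in coordinates where $h(v,v)=\sum\epsilon_b|v_b|^2$ with $\epsilon_b=\pm1$. In denominators we abbreviate $h(v,v)$ to $h$.

\begin{lemma}\label{lmAv}
Let $x_i,y_i\in H$, and $\Phi(v)=\prod_{i=1}^rh(x_i,v)h(v,y_i)$. On $\PP H^+$ we have
$$(N)_r\,\frac{\Phi}{h^r}\,\Omega^{N-1}=\sum_{\sigma\in\mathfrak{S}_r}\prod_{i=1}^rh(x_i,y_{\sigma(i)})\ \Omega^{N-1}+d\Big(\sum_{j=1}^rc_j\,d^c\frac{\square^{r-j}\Phi}{h^j}\wedge\Omega^{N-2}\Big),$$
where the constants $c_j$ depend only on $N$ and $r$. The last term is absent if $N=1$.
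\end{lemma}

\dem For any polynomial $P$ of bidegree $(j,j)$ in $(v,\bar v)$, we claim that
\begin{equation}\label{eqLap}
(N-1)\,dd^c\frac{P}{h^j}\wedge\Omega^{N-2}=\Big(\frac{\square P}{h^{j-1}}-j(j+N-1)\frac{P}{h^j}\Big)\Omega^{N-1},
\end{equation}
the left side being $0$ if $N=1$. By invariance under the unitary group of $h$, it suffices to check this at $v=(1,0,\dots,0)$ with $\epsilon_1=1$, in the chart $v_1=1$. There the left side is $\Omega^{N-1}$ multiplied by
$$\sum_{b\geq2}\epsilon_b\,\partial_b\bar\partial_b(P/h^j)=\square P-\partial_1\bar\partial_1P-j(N-1)P .$$
By Euler's identity $\partial_1\bar\partial_1P=j^2P$ at this point, which proves the claim.

Now apply (\ref{eqLap}) to $P=\square^{r-j}\Phi$ for $j=r,\dots,1$. The lemma follows, because $\prod_{j=1}^rj(j+N-1)=r!\,(N)_r$ and $\square^r\Phi=r!\sum_\sigma\prod_ih(x_i,y_{\sigma(i)})$. \carre

\begin{proposition}\label{prElim}
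We have $\displaystyle(N)_r\int_U\Omega^{N-1}\wedge\eta_1\wedge\dots\wedge\eta_r=\int_U\Omega^{N-1}\wedge\det(\beta_{ij})$, and both integrals converge absolutely.
\end{proposition}

\dem The identity of Lemma \ref{lmAv} is linear in each $x_i$ and antilinear in each $y_i$. Expand the $\theta_i$ in a local flat frame of $H$, and substitute $\theta_i$ for both $x_i$ and $y_i$, multiplying the coefficient $1$-forms in the order $x_1,y_1,\dots,x_r,y_r$. These $1$-forms are closed, so the exact term remains exact.

By (\ref{eqOm}), the product of a form with $\Omega^{N-1}$ depends only on its restriction to the level sets of $v$. Hence Lemma \ref{lmForms}(iii) applies to the left side. On the right side, moving the coefficient of $y_{\sigma(i)}$ next to that of $x_i$, for all $i$, produces the sign of $\sigma$. After multiplication by $(-2\imath)^r$, Lemma \ref{lmForms}(i) yields
\begin{equation}\label{eqTrans}
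(N)_r\,\Omega^{N-1}\wedge\eta_1\wedge\dots\wedge\eta_r=\Omega^{N-1}\wedge\det(\beta_{ij})+dT .
\end{equation}
To describe $T$, note that $\square^{r-j}\Phi/h^j$ is a sum of products of the functions $h(x_i,y_{i'})$ and $h(x_i,v)h(v,y_{i'})/h$, and that
$$\partial\big(h(x,v)h(v,y)/h\big)=h(x,v)h(\nabla v,y)/h .$$
So $T$ is a universal polynomial in $\Omega$, in the forms
$$h(\theta_i,\theta_{i'}),\qquad h(\theta_i,v)\wedge h(v,\theta_{i'})/h,\qquad h(\theta_i,v)\wedge h(\nabla v,\theta_{i'})/h,$$
and in their conjugates. In particular it is defined on all of $U$.

Consider the K\"ahler form
$$\kappa=(A-dd^c\log Y)+(\Omega+2\lambda)+\sum_i\beta_{ii}.$$
Its first term is at least $A/2+d\log Y\wedge d^c\log Y$. Thus $\kappa$ is tame, and it has finite volume by Lemma \ref{lmTame}(i). Measure forms with $\kappa$ and with the Hodge norm. Then $d\log Y$ is bounded, $\Omega$ and $\nabla v/\|v\|$ are bounded by (\ref{eqdom}), and the $\theta_i$ are bounded by Lemma \ref{lmForms}(ii). Since $|h(x,y)|\leq\|x\|\|y\|$ and $h(v,v)=\|v\|^2$, the form $T$ and the first two terms of (\ref{eqTrans}) are bounded. Hence so is $dT$.

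We conclude by Gaffney's cut-off argument \cite{Gaf}. Let $\chi$ be a smooth function with compact support, equal to $1$ near $0$. Then
$$\int_U\chi(\varepsilon\log Y)\,dT=-\varepsilon\int_U\chi'(\varepsilon\log Y)\,d\log Y\wedge T=O(\varepsilon).$$
Dominated convergence gives $\int_UdT=0$. \carre

\section{Vanishing on the boundary}\label{secVan}

Let $Z$ be a connected component of an intersection of some of the divisors $D_l$. We will show that certain classes vanish in $H^*(Z,\Q)$. Vanishing statements for powers of $\xi$ on boundary strata also play a role in \cite{CMSZ,Sau,MP}.

We are free to replace $Z$ by a smooth projective variety which is generically finite and surjective over it, since the pull-back in rational cohomology is injective. So we may assume that the restrictions of $\X$ and $\hat\X$ to $Z$ are obtained by gluing, along sections, families of pointed stable curves which are generically smooth. For a component $C$ of the normalization of the general fibre of $\X$ over $Z$, let $\hat C$ be the smooth, possibly disconnected, curve above it. Put $N_C=\dim H^1(\hat C,\C)_\zeta$. We say that $C$ is \emph{split} if $\hat C$ consists of $k$ copies of $C$. We say that $C$ is \emph{null} if the forms in $\LL$ vanish identically on $\hat C$. Let $\gamma$ be the general value of $\gamma(m)$ on $Z$.

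\begin{lemma}\label{lmXi}
If $\gamma>0$, or if $N_C>0$ for some null component $C$, then $\xi^{N-1}=0$ on $Z$. In particular, $\xi^{N-1}\cdot[D_l]=0$ for every bad divisor $D_l$.
\end{lemma}

\dem Let $\Gamma$ be the dual graph of the general fibre of $\hat\X$ over $Z$. The first cohomology of a nearby smooth fibre has a $\tau$-invariant filtration with quotients $H^1(\Gamma)$, $\bigoplus H^1(\hat C)$ and $H_1(\Gamma)$. Hence $N=2\gamma+\sum N_C$.

Let $E_C$ and $E'_C$ be the $\zeta$- and $\bar\zeta$-eigenbundles of the Hodge bundle of the family $\hat C$. The bundle $W_C=E_C\oplus(E'_C)^*$ has rank $N_C$, and its total Chern class in rational cohomology is $1$. This is the equivariant Mumford relation \cite{BGP}. It expresses that $W_C$ is the graded bundle of the canonical extension of a flat bundle with unipotent monodromy.

Taking residues at the gluing sections gives an exact sequence on $Z$,
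$$0\longrightarrow\textstyle\bigoplus E_C\longrightarrow E\longrightarrow\mathcal{O}_Z^{\gamma}\longrightarrow0 .$$
So $W=E\oplus\bigoplus(E'_C)^*$ has rank $N-\gamma$ and total Chern class $1$. As $\LL$ is a subbundle of $W$, the top Chern class of $W\otimes\LL^{-1}$ vanishes. This class is $\xi^{N-\gamma}$, which settles the case $\gamma>0$.

If $\gamma=0$, then $\LL$ is a subbundle of the sum of the $W_C$ over the components which are not null. By assumption this sum has rank less than $N$, and the same argument applies. \carre

\begin{lemma}\label{lmDim}
Assume that the general fibre over $Z$ is singular, that $\gamma=0$, and that $N_C=0$ for all null components. Then there is a component $C$ with the following property. If $r_C$ is the number of integral points on $C$, then the image of $Z$ in the moduli space of $C$, pointed by its marked points and nodes, has dimension at most $r_C-1$, and at most $r_C-2$ if $C$ is split.
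\end{lemma}

\dem Let $m$ be a general point of $Z$. Take a disc in $M$, with coordinate $t$, which meets $D$ only at its centre $m$, and a generator $\omega$ of $\LL$ over it. We rescale $\omega$ on each component, as in the construction of twisted differentials \cite{BCGGM}. Let $o_C\geq0$ be the order of vanishing of $\omega$ along the components above $C$, and let $\omega_C$ be the restriction of $t^{-o_C}\omega$ to $\hat C$. Away from the nodes, $\omega_C$ is holomorphic, and it vanishes only at marked points, to the same orders as $\omega$.

The span of the vanishing cycles is isomorphic to $H^1(\Gamma_m)$ as a $\tau$-module. Since $\gamma=0$, the periods of $\omega$ on these cycles are zero. In particular the forms $\omega_C$ have no residues.

Consider a node $xx'=t^e$, where $x$ is a coordinate on $\hat C$, $x'$ is a coordinate on $\hat C'$, and $o_C\leq o_{C'}$. Near this node $\omega$ has no zeros outside $t=0$. Hence
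$$\omega=u\,t^{o_C}x^b\,\frac{dx}{x},\qquad u\text{ a unit},\quad b\geq0,\quad o_{C'}=o_C+eb .$$
If $b$ were $0$, the form $\omega_C$ would have a non-zero residue. So $o_{C'}>o_C$, and $\omega_{C'}$ has a pole at the node.

Now choose $C$ with $o_C$ maximal. It contains a node, so $o_C>0$. As $m$ is general, $C$ is null, and so $N_C=0$. The form $\omega_C$ has no residues, hence it defines a class in $H^1(\hat C,\C)_\zeta=0$. Therefore $\omega_C=df$, where $f$ is a meromorphic function on $\hat C$ with $f\circ\tau=\zeta f$. The poles of $f$ are exactly the nodes. Its degree is bounded independently of $m$, because the zeros of $df$ have prescribed orders. Moreover $f$ vanishes above the non-integral marked points, since these preimages are fixed by non-trivial powers of $\tau$.

The function $f^k$ descends to a map $F:C\to\PP^1$. All the critical points of $F$, and all the marked points and nodes of $C$, lie above $0$, $\infty$ and the $r_C$ finite values $F(p_i)$ at the integral points of $C$. At least one of the $F(p_i)$ is non-zero. Otherwise $F$ would be a power map on $\PP^1$, and $C$ would have at most two special points, contrary to stability. So these values define a point of $\PP^{r_C-1}$. A branched cover of bounded degree is determined by its branch values up to finitely many choices. Hence the pointed curve $C$ belongs to a constructible set of dimension at most $r_C-1$, independent of $m$.

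If $C$ is split, it carries no non-integral marked point, and we can view $f$ itself as a function on $C$. Its critical points and the special points of $C$ lie above $\infty$ and the values $f(p_i)$. By stability again, at least two of these values are distinct. Up to affine transformations they depend on $r_C-2$ parameters, so the bound improves to $r_C-2$.

The choice of $C$ may depend on $m$, but one of the finitely many choices occurs for a Zariski dense set of points $m$. This component has the required property. \carre

\begin{proposition}\label{prVan}
We have $\xi^{N-1}\det(\mathbf{b}_{ij})=\xi^{N-1}\psi_1\cdots\psi_r$ in $H^*(M,\C)$.
\end{proposition}

\dem For $I\subset\{1,\dots,r\}$, let $Q_l^I$ be the principal submatrix of $Q_l$ indexed by $I$. Then
$$\det(\mathbf{b}_{ij})=\sum_I(-1)^{|I|}\prod_{i\notin I}\psi_i\cdot\det\Big(\sum_{l\ \rm good}Q_l^I\,[D_l]\Big).$$
Fix $I\neq\varnothing$. Expand the last determinant as a polynomial in the symbols $[D_l]$, and consider a monomial with non-zero coefficient. Let $\Lambda$ be the set of indices $l$ occurring in it. The matrices $Q_l^I$, $l\in\Lambda$, have no common non-zero null vector, since $\det(\sum_{l\in\Lambda}x_lQ_l^I)$ is not identically zero. The monomial is a multiple of the class of $\bigcap_{l\in\Lambda}D_l$. So it suffices to show that $\xi^{N-1}\prod_{i\notin I}\psi_i$ vanishes on each component $Z$ of this intersection.

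By Proposition \ref{prGreen}(ii) and semi-definiteness, no non-zero vector supported on $I$ is neutral at a point of $Z$. If $p_i$ lies on a component $C$ which is not split, each component of $\hat C$ has a non-trivial stabilizer, so $P_i$ has degree zero on it. If $p_i$ and $p_j$ lie on the same component, the multidegrees of $P_i$ and $P_j$ are proportional. Consequently, \emph{the points $p_i$, $i\in I$, lie on distinct split components.} In particular the general fibre over $Z$ is singular, because $\hat X_m$ is connected and $k\geq2$.

If Lemma \ref{lmXi} applies to $Z$, we are done. Otherwise, let $C$ be given by Lemma \ref{lmDim}. The product $\prod_{i\notin I}\psi_i$ contains the classes of all $r_C$ integral points of $C$ if $C$ is not split, and of at least $r_C-1$ of them if $C$ is split. These classes are pulled back from the image of $Z$ in the moduli space of $C$. In both cases their number exceeds the dimension of this image, so their product is zero. \carre

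\section{Proof of Theorem \ref{thB}}\label{secPf}

By Propositions \ref{prElim} and \ref{prVan}, the identity (\ref{eqGoal}) reduces to
\begin{equation}\label{eqLast}
\int_U\Omega^{N-1}\wedge\det(\beta_{ij})=\int_M\xi^{N-1}\det(\mathbf{b}_{ij}).
\end{equation}
This is not automatic, since the error term in Proposition \ref{prGreen} is unbounded near the bad divisors.

Let $c^1,\dots,c^r\in\C^r$ and $t>0$. By (\ref{eqbeta}) and Proposition \ref{prGreen}(i), we can write
$$\alpha_i:=\beta(c^i)+tA=\alpha_i^0+dd^cu_i,\qquad|u_i|\leq CY_{\rm bad},$$
where $\alpha_i^0$ is smooth on $M$ and represents $\mathbf{b}(c^i)+t[A]$, and $C$ does not depend on $t$. For $t$ large, the smooth forms $\alpha_i^\pm=\alpha_i^0\pm C\,dd^cY_{\rm bad}$ are positive. By (\ref{eqOm}), the closed form $S_0=(-1)^\nu\Omega^{N-1}$ is locally the pull-back of a positive volume form by a holomorphic map. Its products with semi-positive $(1,1)$-forms are therefore positive. Its products with $r$ tame forms are integrable, by Lemma \ref{lmTame}(i). Applying Lemma \ref{lmComp} to one factor at a time, with $f=CY_{\rm bad}\pm u_i\geq0$, we get
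$$\int_US_0\wedge\prod_i\alpha_i^-\ \leq\ \int_US_0\wedge\prod_i\alpha_i\ \leq\ \int_US_0\wedge\prod_i\alpha_i^+ .$$
The outer integrals are intersection numbers, by Lemma \ref{lmTame}(ii). The classes of $\alpha_i^\pm$ differ from that of $\alpha_i^0$ by a combination of bad divisors, and these are annihilated by $\xi^{N-1}$ according to Lemma \ref{lmXi}. So the outer integrals are equal, and
$$\int_U\Omega^{N-1}\wedge\prod_i\big(\beta(c^i)+tA\big)=\int_M\xi^{N-1}\prod_i\big(\mathbf{b}(c^i)+t[A]\big).$$
Both sides are polynomials in $t$, so they also agree at $t=0$. By polarization, each $\beta_{ij}$ is a linear combination of forms $\beta(c)$, and $\mathbf{b}_{ij}$ is the same combination of the classes $\mathbf{b}(c)$. This gives (\ref{eqLast}), and with it Theorem \ref{thB}. \carre

\section{Proof of Corollary \ref{corC}}\label{secCor}

Let $k=2$, and let $\hat\Sigma\subset\hat X$ be the preimage of $\Sigma$. The Masur--Veech measure $\mu_{\rm MV}$ gives covolume $1$ to the lattice of the elements of $V$ whose periods on the anti-invariant part $H_1^-$ of $H_1(\hat X,\hat\Sigma;\Z)$ lie in $\Z[\imath]$. The number $\vol(\mathcal{Q})$ is $2(N+r)$ times the measure of the set of differentials of area at most $1/2$. We may assume that $\mathcal{Q}$ is connected, and we put $B=\PP\mathcal{Q}$.

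Lift the triangulation to $\hat X$. The involution $\tau$ acts freely on edges and triangles. Let $x$ be a $1$-chain representing an element of $H_1^-$, so that $x+\tau x=\partial y$. Then $y-\tau y$ is an anti-invariant $2$-cycle, hence zero. So $y=y'+\tau y'$, and $x-\partial y'$ is an anti-invariant chain. This shows that $H_1^-$ is generated by the classes $e-\tau e$, where $e$ is an edge. The Masur--Veech lattice is therefore $\frac12V_{\Z[\imath]}$, where $V_{\Z[\imath]}$ consists of the cocycles with values in $\Z[\imath]$.

Over $\Z$, the cokernel of $\delta$ is $\Z/2\Z$, since the dual graph is connected and the holonomy is non-trivial. Over $\Z[\imath]$ the image of $\delta$ thus has covolume $4$, and $V_{\Z[\imath]}$ has covolume $1/4$ for $\mu_\Tr$. It follows that $\mu_{\rm MV}=4^{N+r+1}\mu_\Tr$.

The vectors $x$ and $-x$ of $V$ define the same quadratic differential. Bounding the area by $1/2$ rather than $1$ multiplies the measure by $2^{-(N+r)}$. Hence
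$$\vol(\mathcal{Q})=2(N+r)\cdot\tfrac12\cdot2^{-(N+r)}\cdot4^{N+r+1}\,\Vol(B)=(N+r)\,2^{N+r+2}\,\Vol(B).$$
Here $\nu=N/2$, so $C_a=2^{-s}(2\pi\imath)^N/(N+r)!$. Also $\xi=\frac12c_1(\mathcal{O}(1))$. Theorem \ref{thB} now gives the stated formula. \carre

\appendix

\section{Proof of Proposition \ref{prGreen}}

That height pairings degenerate to electrical energies on the dual graph is well known, see \cite{HdJ,ABBF}. We give a direct proof of the uniform estimate that we need, which includes the diagonal terms.

Fix $c\in\C^r$ and $m\in M$. Let $t_l$ be local equations of the components of $D$ through $m$, and put $y_l=-\log|t_l|^2=Y_l+O(1)$. The family is smooth over $U$. So the node corresponding to an edge $e$ of $\Gamma_m$ has an equation $xx'=\prod t_l^{n_{el}}$, with integers $n_{el}\geq0$ not all zero. Give $e$ the resistance $\ell_e=\sum n_{el}y_l$. Give each vertex a charge, equal to the degree of $P_c$ on the corresponding component.

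Let $J=J(y)$ be the resulting electrical flow, and $\phi$ a potential for it. That is, the total flow out of each vertex is its charge, and $\phi(w)-\phi(w')=\ell_eJ_e$ for an edge $e$ from $w$ to $w'$. The real and imaginary parts of $J$ have no directed cycles, so they are bounded by the sum of the absolute values of the charges. Thus $J$ is bounded independently of $y$.

\begin{lemma}\label{lmEn}
Near $m$ we have $k\,G(c)=\sum_e\ell_e|J_e|^2+O(1)$.
\end{lemma}

\dem Put $G_c=\sum c_iG_i$. Choose fibre coordinates $x$ centred at the points $\hat p_i$, with $\|dx\|=1$ at these points, and transport them by $\tau$. For a $1$-form $\alpha$ on a smooth fibre such that $\alpha-dG_c$ is smooth, let
$$\mathcal{E}(\alpha)=\lim_{\varepsilon\to0}\Big(\frac1{4\pi}\int_{\hat X_\varepsilon}\alpha\wedge*\bar\alpha+k\sum|c_i|^2\log\varepsilon^2\Big),$$
where $\hat X_\varepsilon$ is the complement of the $kr$ discs $|x|<\varepsilon$. Green's formula shows that $G(c)$ is real and that $\mathcal{E}(dG_c)=kG(c)$.

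Fix $\varepsilon_0$ small. Cut the fibres near $m$ into the necks $\{|x|,|x'|<\varepsilon_0\}$, the $kr$ discs of radius $\varepsilon_0$, and connected compact pieces $K_w$ indexed by the vertices of $\Gamma_m$. The $K_w$ form smooth families over a whole neighbourhood of $m$.

We define a function $f$ approximating $G_c$. On the neck of an edge from $w$ to $w'$, where $x$ is the coordinate on the side of $w$, put
$$f=\phi(w)+J_e\log|x|^2=\phi(w')-J_e\log|x'|^2 .$$
On the disc around $\tau^b\hat p_i$, adjacent to $K_w$, put $f=\phi(w)-\zeta^bc_i\log|x|^2$. Extend $f-\phi(w)$ to $K_w$ by multiplying these logarithms by fixed cut-off functions. Since $J$ is bounded, $df$ and its derivatives are uniformly bounded on $K_w$.

On $K_w$, the form $d*df$ is supported in the interior. Its integral is zero, because the flow out of $w$ equals the charge. So it is the differential of a uniformly bounded $1$-form supported in the interior of $K_w$. Subtracting these $1$-forms from $*df$, we obtain a form $*\alpha$ which is closed away from the support of $P_c$. The form $\alpha$ equals $df$ on the necks and discs, and $\|\alpha-df\|_{L^2}=O(1)$. Integrating over the necks gives $\mathcal{E}(\alpha)=\sum\ell_e|J_e|^2+O(1)$.

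Finally, $\sigma=\alpha-dG_c$ is smooth and co-closed on $\hat X$. So it is orthogonal to $d(f-G_c)$ and to $dG_c$; in the second case, the boundary terms in the integration by parts are $O(\varepsilon\log\varepsilon)$. As $\alpha-df=\sigma-d(f-G_c)$, the first orthogonality gives $\|\sigma\|_{L^2}=O(1)$. The second gives $\mathcal{E}(\alpha)=\mathcal{E}(dG_c)+\frac1{4\pi}\|\sigma\|_{L^2}^2$. \carre

Lemma \ref{lmEn} can be rewritten as
$$G(c)=\sum_l\Big(\frac1k\sum_en_{el}|J_e(y)|^2\Big)\,y_l+O(1),$$
and the coefficient of each $y_l$ is bounded. Suppose that $D_l$ is good. The charges satisfy $\tau_*P_c=\bar\zeta P_c$, and the resistances are $\tau$-invariant. By uniqueness of the electrical flow, $\tau_*J=\bar\zeta J$. Thus $J(y)-J(y')$ is a cycle in the $\bar\zeta$-eigenspace, for any $y$ and $y'$.

The dual graph at a general point of $D_l$ is obtained from $\Gamma_m$ by contracting the edges with $n_{el}=0$, and it has no non-zero cycle in this eigenspace. Hence $J_e(y)$ does not depend on $y$ when $n_{el}>0$. It depends linearly on $c$, and it is zero if $c$ is neutral at $m$. So the coefficient of $y_l$ is a positive semi-definite Hermitian form $Q_l(c)$, independent of $y$, which vanishes on the vectors neutral at $m$.

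The number $Q_l(c)$ is the limit of $G(c)/Y_l$ at the points of $D_l$ near $m$ which lie on no other component of $D$. It is therefore locally constant as a function of $m\in D_l$, hence constant. This proves (ii). Covering $M$ by finitely many of these neighbourhoods gives (i). \carre

\end{document}
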